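\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\HD}{\operatorname{Hdim}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Hausdorff dimension of divergent directions on translation surfaces}
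\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37D40, 32G15; Secondary 37C45}
\keywords{Divergent geodesics, lattice surfaces, Hausdorff dimension, quasi-radial trees}

\begin{abstract}
We compute, for every translation surface, the Hausdorff dimension of the set of directions whose Teichm\"uller ray diverges in the stratum. There are only two possibilities.
\begin{itemize}
\item The surface is a lattice surface, and the set is countable.
\item The surface is not a lattice surface, and the set has dimension $1/2$.
\end{itemize}
In the second case, the rays that diverge more slowly than any prescribed rate already have dimension $1/2$. No genericity or Diophantine assumption is made, so the result applies to every rational billiard. It extends a dichotomy of Cheung, Hubert and Masur from slit tori to all surfaces.
\end{abstract}

\maketitle
\tableofcontents

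\section{Introduction}

Let $X$ be a translation surface of area one. Its singular set $\Sigma$ is finite and non-empty, and may include marked points. The group $G=\mathrm{SL}_2(\R)$ acts on the stratum $\HH$ of $X$. Write
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_\tau=\begin{pmatrix}1&\tau\\0&1\end{pmatrix},
\]
and let $k_\theta$ be a rotation making the direction $\theta$ vertical. We denote by $\sys$ the length of the shortest saddle connection. A direction $\theta$ is \emph{divergent} if $\sys(g_tk_\theta X)\to0$ as $t\to\infty$. Equivalently, the ray $g_tk_\theta X$ eventually leaves each compact subset of $\HH$. Let $\Div(X)$ be the set of these directions.

The direction of a saddle connection is always divergent. We call $X$ a \emph{lattice surface} if its stabilizer in $G$, the Veech group, is a lattice. For such a surface there are no other divergent directions, by work of Veech \cite{Vee89}. This paper answers the following question.

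\begin{quest}\label{qn}
For which surfaces $X$ is $\Div(X)$ uncountable? Which values can its Hausdorff dimension $\HD\Div(X)$ take?
\end{quest}

\subsection{Statement of results: the dichotomy}

\begin{thm}\label{main}
For every translation surface $X$, exactly one of the following holds.
\begin{enumerate}
\item $X$ is a lattice surface, and $\Div(X)$ is the countable set of directions of saddle connections.
\item $X$ is not a lattice surface, and $\HD\Div(X)=1/2$.
\end{enumerate}
\end{thm}

The new content is the lower bound in (2). We prove it in a stronger form, see Section~\ref{sec-main}.

\begin{thm}\label{slow}
Suppose that $X$ is not a lattice surface, and let $\varphi:[0,\infty)\to[1,\infty)$ tend to infinity. Then the set of $\theta\in\Div(X)$ such that $\sys(g_tk_\theta X)\ge 1/\varphi(t)$ for all large $t$ has Hausdorff dimension $1/2$.
\end{thm}

Theorem~\ref{main} gives a dynamical characterization of the lattice property.

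\begin{cor}\label{char}
A translation surface is a lattice surface if and only if it has only countably many divergent directions.
\end{cor}

Here is what was known. Masur \cite{Mas92} proved that minimal non-uniquely ergodic directions are divergent and have dimension at most $1/2$. Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik \cite{AAEKMU} extended this bound to the directions that diverge \emph{on average} in the stratum. Apisa and Masur \cite{AM} showed that this larger set has dimension exactly $1/2$ on every surface. Their result includes lattice surfaces, so it gives no lower bound for $\Div(X)$.

Lower bounds for $\Div(X)$ have mostly come from non-ergodic directions. Masur and Smillie \cite{MS91} obtained positive dimension for almost every surface of genus at least two. Cheung \cite{Che03} found the first surfaces with dimension $1/2$. This value was established for almost every surface in $\HH(2)$ by Athreya and Chaika \cite{AC15}, and in the hyperelliptic components by Chaika and Masur \cite{CM20}. Recently Wei \cite{Wei26a} obtained it for almost every surface in $\HH(g-1,g-1)$ when $g=3$ or $g$ is even, and Wei and Yang \cite{WY26} studied eigenform loci. Slowly divergent rays were constructed by Cheung \cite{Che04}, and on typical surfaces in $\HH(1,1)$ by Wei \cite{Wei26b}.

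Less was known about individual surfaces. Cheung and Masur \cite{CM06} found uncountably many minimal non-ergodic directions on each non-lattice surface of genus two. The closest precursor of Theorem~\ref{main} is \cite[Theorem 1.2]{CHM11}, where Cheung, Hubert and Masur prove it for a one-parameter family of pairs of slit tori.

Theorem~\ref{main} cannot be deduced from the existence of non-ergodic directions. Smillie and Weiss \cite{SW08} constructed a non-lattice surface on which each direction is periodic or uniquely ergodic. For their surface we obtain the following.

\begin{cor}
There is a translation surface with no minimal non-uniquely ergodic direction whose uniquely ergodic divergent directions have Hausdorff dimension $1/2$.
\end{cor}

\subsection{Proof ingredients: quasi-radial trees, traps, and Galois conjugates}

Our model is the work of Mj and Yang \cite{MY25} on escaping geodesics in negative curvature, which develops constructions of Bishop--Jones \cite{BJ97} and Fern\'andez--Meli\'an \cite{FM01}. They choose regions further and further out in a manifold, each carrying many \emph{loops}, and join consecutive regions by \emph{bridges}. The loops are repeated until the length of the next bridge is negligible. The resulting paths lift to a quasi-radial tree whose boundary has large dimension.

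We build such a tree in the Teichm\"uller disc of $X$. The Veech group is usually trivial, so there are no closed geodesics to loop around. For us a loop is a return to a compact set $\KK_k$ in the thin part of $\HH$, and a bridge leads from $\KK_k$ to a thinner set $\KK_{k+1}$. Both follow short chains of saddle connections with small cross products, as in \cite{MS91,Che03}. The branching comes from long horocycle arcs, as in \cite{Che03,AM}.\\

\noindent\emph{Traps.} The main difficulty is that $\KK_k$ can contain lattice surfaces, from which no sequence of bridges leads to infinity. Our rays may pass extremely close to them. We call a point of $\KK_k$ a trap if a certain bridge is missing there. Adapting an argument of Smillie and Weiss \cite{SW10}, we show that the traps in $\KK_k$ lie on finitely many $G$-orbits. Near a trap we keep looping until a short enough bridge appears. Thus the number of repetitions depends on the branch. A cohomological argument shows that only countably many branches wait forever, provided that no trap lies on the orbit of $X$.\\

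\noindent\emph{Galois conjugates.} This last condition needs proof, since a non-lattice surface can have an infinitely generated Veech group with many parabolic elements \cite{HS04,McM03}. We show that on such a surface a cylinder in a parabolic direction cannot have small non-zero cross product with a saddle connection (Proposition~\ref{gap}). The reason is that the areas of the cylinders in that direction have Galois conjugates of one sign.\\

\noindent\textbf{Organization of the paper.} Section~\ref{sec-prel} fixes notation and states the results we quote. Section~\ref{sec-tree} bounds the dimension of the ends of a tree built from patterns. Section~\ref{sec-count} counts returns of horocycles to the thin part, and Section~\ref{sec-par} treats parabolic directions. The theorems are proved in Section~\ref{sec-main}. Section~\ref{sec-further} covers quadratic differentials and billiards.

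\section{Preliminaries}\label{sec-prel}

The stratum $\HH$ is fixed, and constants may depend on it. See \cite{MT02} for background.

Cylinders are open, maximal and disjoint from $\Sigma$. The \emph{core} of a cylinder is the holonomy of one of its closed geodesics, and its \emph{modulus} is its height divided by its circumference. The \emph{height} of a saddle connection or core is the absolute value of its vertical component. For saddle connections or cores $v,w$, we write $v\wedge w$ for the absolute value of the determinant of their holonomies. This number is $G$-invariant. A \emph{pair} consists of two non-parallel saddle connections.

All triangulations by saddle connections have the same number $N$ of triangles. Hence a surface contains at most $N$ disjoint cylinders. The function $\sys$ is continuous and the sets $\{\sys\ge\rho\}$ are compact. Saddle connections persist under small deformations. If $Y_n\to Y$, then saddle connections of bounded length on $Y_n$ subconverge to concatenations of parallel saddle connections on $Y$.

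\begin{thm}\label{quoted}
The following hold.
\begin{enumerate}
\item \cite{SW10} A non-lattice surface has pairs $(v,w)$ with $v\wedge w$ arbitrarily small.
\item \cite{Vor05} There are $a_0\in(0,1]$ and $R_0\ge1$ such that each $Y\in\HH$ has a cylinder of area at least $a_0$ and circumference at most $R_0$.
\item \cite[Theorem 6.3]{MW02} There are $\rho_0,c_0>0$ with the following property. Let $0<\kappa\le\rho_0$ and $\Lambda>0$. Suppose that each saddle connection of $Y$ has length at least $\kappa$ on $h_\tau Y$ for some $\tau\in[0,\Lambda]$. Then $\sys(h_\tau Y)\ge c_0\kappa$ for a set of $\tau\in[0,\Lambda]$ of measure at least $3\Lambda/4$.
\item \cite{AAEKMU} $\HD\Div(Y)\le1/2$ for every $Y$.
\end{enumerate}
\end{thm}

If $Y$ has marked points, then (4) is applied to a finite cover ramified at every point over $\Sigma$ and nowhere else. This cover has the same divergent directions.

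\subsection{The Teichm\"uller disc}
Let $\D=\SO\backslash G$, with basepoint $o$ and metric
\[
d(\SO g,\SO g')=\log\|g'g^{-1}\|.
\]
This is the hyperbolic plane of curvature $-4$. Its boundary is the circle of directions. The angle at $P\in\D$ between boundary points $\xi,\xi'$ is comparable to $e^{-2\langle\xi,\xi'\rangle_P}$, where $\langle\cdot,\cdot\rangle_P$ is the Gromov product.

Given $Y\in\HH$, the point $P=\SO g$ determines the surface $gY$ up to rotation. We evaluate rotation-invariant functions and sets at $P$ through this surface. The length $|v|_P$ of a saddle connection $v$ has $1$-Lipschitz logarithm, and so does $\sys$. The set
\[
H(v,r)=\{P\in\D:|v|_P\le r\}
\]
is a horoball centred at the direction $\xi_v$ of $v$. The angle at $P$ between $\xi_v$ and $\xi_w$ is twice the angle $\angle(v,w)\in[0,\pi/2]$ measured on $gY$. For a pair $(v,w)$ there is a unique point $P(v,w)$ at which $v$ and $w$ are orthogonal and both have length $\sqrt{v\wedge w}$.

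\begin{defn}
Saddle connections $u_1,\dots,u_m$ form an \emph{$r$-chain} from $P$ to $Q$ if $P\in H(u_1,r)$, $Q\in H(u_m,r)$, and $u_i\wedge u_{i+1}\le r^2$ for all $i<m$.
\end{defn}

\begin{lem}\label{chain}
There is an absolute constant $C_1$ such that, if an $r$-chain with at most six terms joins $P$ to $Q$, then $\sys<C_1r$ on $[P,Q]$.
\end{lem}
\begin{proof}
Consecutive horoballs $H(u_i,r)$ and $H(u_{i+1},r)$ are nested or both contain $P(u_i,u_{i+1})$. By convexity, $P$ and $Q$ are joined by at most six geodesic segments on which $\sys\le r$. By hyperbolicity, $[P,Q]$ lies within an absolute distance of their union.
\end{proof}

\subsection{Periods}
Let $\widetilde\HH$ be the space of marked surfaces over $\HH$, with underlying surface $(S,\Sigma)$. The mapping class group acts on it properly discontinuously. The horizontal and vertical periods of $Y\in\widetilde\HH$ are classes $\mathbf x(Y),\mathbf y(Y)\in H^1(S,\Sigma;\R)$, and they determine $Y$ locally. The plane $V(Y)$ that they span is constant on $G$-orbits. Local injectivity of periods gives a converse:
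\begin{equation}\label{sameV}
\text{if $Y_n,Z_n\to Y$ and $V(Y_n)=V(Z_n)$, then $Z_n=A_nY_n$ for large $n$, with $A_n\to\mathrm{Id}$ in $G$.}
\end{equation}
We also use the norm $\|\zeta\|_Y=\sup_u|\zeta(u)|/|u|$ on $H^1(S,\Sigma;\R)$, where $u$ ranges over the saddle connections of $Y$. It depends continuously on $Y$ \cite[\S2.2]{AGY06}. Since $g_t$ multiplies lengths by at most $e^t$,
\begin{equation}\label{monotone}
\|\zeta\|_Y\le\|e^t\zeta\|_{g_tY}\qquad(t\ge0).
\end{equation}

\section{Hausdorff dimension of trees built from patterns}\label{sec-tree}

This section concerns only the hyperbolic plane. It is a version of \cite[\S3]{MY25} in which the parameters may vary from branch to branch. Fix $\ep\in(0,1/10)$.

\begin{defn}
A finite set $A\subset\D$ is a \emph{pattern at $P$ of length $L$} if
\begin{align}
\tag{P1}&(1-\ep)L\le d(P,Q)\le L&&\text{for all }Q\in A,\\
\tag{P2}&\langle Q,Q'\rangle_P\le(1-2\ep)L&&\text{for all distinct }Q,Q'\in A,\\
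\tag{P3}&|A|\ge e^{(1-6\ep)L}.
\end{align}
\end{defn}

\subsection{Quasi-radial trees}

\begin{lem}\label{tree}
There is $L_0=L_0(\ep)$ with the following property. Consider a tree with vertices in $\D$ and root $P_0$ such that:
\begin{enumerate}
\item[(T1)] the children of each vertex $P$ form a pattern at $P$ of length $L(P)\ge L_0$;
\item[(T2)] at each vertex other than the root, the parent and any child subtend an angle at least $1/8$.
\end{enumerate}
Then along each branch $P_0,P_1,\dots$ the distance $d(P_0,P_n)$ increases by at least $1$ at each step. The branch converges to a point $\xi\in\partial\D$, and the broken geodesic through it stays within an absolute Hausdorff distance of $[P_0,\xi)$. Suppose also that
\begin{enumerate}
\item[(T3)] $L(P)\le\ep\, d(P_0,P)$ for all but finitely many vertices $P$.
\end{enumerate}
Then the set of limits of branches, with any countable set removed, has Hausdorff dimension at least $(1-6\ep)/(2+2\ep)$.
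\end{lem}

\begin{proof}
A broken geodesic with angles at least $1/8$ and sufficiently long segments is a uniform quasi-geodesic \cite[Ch.~III.H]{BH99}. By the Morse lemma, each of its subpaths lies within an absolute Hausdorff distance $D_0$ of the geodesic with the same endpoints. This gives the first assertions when $L_0$ is large.

Let two branches, with limits $\xi$ and $\xi'$, split at $P$ through children $Q\ne Q'$. Put $L=L(P)$. Both $\langle\xi,Q\rangle_P$ and $\langle\xi',Q'\rangle_P$ are at least $(1-\ep)L-O(1)$, with an absolute constant. By hyperbolicity,
\[
(1-2\ep)L\ge\langle Q,Q'\rangle_P\ge\min\{\langle Q,\xi\rangle_P,\langle\xi,\xi'\rangle_P,\langle\xi',Q'\rangle_P\}-O(1).
\]
For $L_0$ large this forces $\langle\xi,\xi'\rangle_P\le L$. Hence
\begin{equation}\label{sep}
\langle\xi,\xi'\rangle_{P_0}\le d(P_0,P)+L(P).
\end{equation}
In particular, distinct branches have distinct limits.

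Distribute a unit mass along the tree by dividing the mass of each vertex equally among its children. By (P1) and (P3), the vertex $P$ has mass at most $e^{-(1-6\ep)d(P_0,P)}$. The resulting measure $\mu$ on $\partial\D$ has no atoms.

Let $U\subset\partial\D$ be an arc of small length $r$ with $\mu(U)>0$. Let $P$ be the last vertex common to all branches ending in $U$. Two of them split at $P$. By \eqref{sep} and the smallness of $r$, the vertex $P$ is not one of the exceptions in (T3). So $r\ge c\,e^{-2(1+\ep)d(P_0,P)}$ for a constant $c>0$, and
\[
\mu(U)\le e^{-(1-6\ep)d(P_0,P)}\le(r/c)^{(1-6\ep)/(2+2\ep)}.
\]
The mass distribution principle finishes the proof.
\end{proof}

\subsection{Patterns from horocycles}
For $g\in G$, the curve $z_\tau=\SO h_\tau g$ is a horocycle. Its centre is the direction that $g$ makes horizontal.

\begin{defn}
A set $\mathcal S\subset\D$ \emph{follows} $\xi\in\partial\D$ if there are such a horocycle centred at $\xi$ and a constant $D$ for which
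\[
\big|\{\tau\in[0,\Lambda]:d(z_\tau,\mathcal S)\le D\}\big|\ge\Lambda/2\qquad\text{for all large }\Lambda.
\]
\end{defn}

\begin{lem}\label{follow}
If $\mathcal S$ follows $\xi$, then $\mathcal S$ contains patterns at $o$ of length at least $L_0$ inside any neighbourhood of $\xi$ in $\D\cup\partial\D$.
\end{lem}
\begin{proof}
Let $\Lambda$ be large. The times in the definition that lie in $[\Lambda/4,\Lambda]$ have measure at least $\Lambda/4$. So they contain a $\Lambda^{5\ep}$-separated set with at least $\Lambda^{1-5\ep}/8$ elements. For each $\tau$ in this set choose $Q_\tau\in\mathcal S$ within $D+1$ of $z_\tau$. With constants independent of $\Lambda$,
\[
d(o,Q_\tau)=\log\Lambda+O(1),\qquad d(Q_\tau,Q_{\tau'})\ge5\ep\log\Lambda-O(1)\quad(\tau\neq\tau').
\]
Thus $\langle Q_\tau,Q_{\tau'}\rangle_o\le(1-5\ep/2)\log\Lambda+O(1)$. Conditions (P1)--(P3) hold with $L=\max_\tau d(o,Q_\tau)$ once $\Lambda$ is large. The points $Q_\tau$ tend to $\xi$ as $\Lambda\to\infty$.
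\end{proof}

\section{Counting returns to the thin part}\label{sec-count}

For $\delta,\rho>0$ define a rotation-invariant function on $\HH$ by
\[
\Psi_{\delta,\rho}(Y)=\max\left\{\frac{\rho}{\sys(Y)},\ \min_{(v,w)}\max\Big\{\frac{|v|}{\delta},\frac{|w|}{\delta},\frac1{2\sin\angle(v,w)}\Big\}\right\},
\]
where $(v,w)$ ranges over pairs. Persistence of saddle connections makes it upper semicontinuous. It is also lower semicontinuous, because a piece of a limit of saddle connections has the limiting direction and at most the limiting length. So $\Psi_{\delta,\rho}$ is continuous, and its sublevel sets are compact.

The next proposition is our source of loops and bridges. The point is that $\rho$ does not depend on how degenerate the given surface is.

\begin{prop}\label{count}
For each $\delta\in(0,1)$ there are $\eta\in(0,\delta^2)$ and $\rho>0$ with the following property. Let $(u,u')$ be a pair on $Y\in\HH$ with $u\wedge u'<\eta$. Then there is a saddle connection $s$, parallel to $u$ or $u'$ and shortest in its direction, such that
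\[
\mathcal S=\{Q\in H(s,\delta):\Psi_{\delta,\rho}(Q)<1\}
\]
follows $\xi_s$.
\end{prop}

We need the Delaunay triangulation of Masur and Smillie \cite[\S4]{MS91}. Each of its triangles is inscribed in an immersed Euclidean disc whose interior misses $\Sigma$. The following estimate is a variant of \cite[\S5]{MS91}.

\begin{lem}\label{delaunay}
If this disc has radius $R\ge2$, then the triangle lies, apart from a set of area at most $4/R$, in a cylinder of circumference at most $1/R$.
\end{lem}
\begin{proof}
The concentric unit disc has area greater than one. So the immersion identifies two of its points, which differ by a vector $z$ with $0<|z|<2$. The immersion is then invariant under translation by $z$ wherever this makes sense. Every chord parallel to $z$ and longer than $|z|$ therefore maps to a closed geodesic. These chords fill a strip of width at least $2\sqrt{R^2-1}\ge R$. They lie in one cylinder, whose height is at least $R$ and whose circumference is thus at most $1/R$. The rest of the disc consists of two caps of width less than $2$ and depth at most $1/R$.
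\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
Put
\[
a=\frac{a_0}{4N},\qquad b_1=\sqrt a,\qquad b_0=\min\Big\{a,\frac{b_1}{16N}\Big\},\qquad R=\max\Big\{\frac4a,\frac2{b_0}\Big\},
\]
and set $\kappa=\min\{\rho_0,\delta^2/(4R)\}$ and $\eta=(\kappa/R_0)^2$. Call a cylinder \emph{large} if its area is at least $a$.

\textbf{Step 1: the horocycle.} At $P(u,u')$, Theorem~\ref{quoted}(2) gives a cylinder $C$ of area at least $a_0$ whose core $c$ has length at most $R_0$. One of $u,u'$ is not parallel to $c$. Let $s$ be a shortest saddle connection parallel to that one. Then $0<s\wedge c\le R_0\sqrt\eta=\kappa$.

Choose $g\in G$ so that $s$ is horizontal and has length $\kappa$ on $Z=gY$. Let $z_\tau=\SO h_\tau g$. On $Z$, the core $c$ has height in $(0,1]$.

Let $E$ be the complement in $Z$ of the large horizontal cylinders of circumference less than $b_0$. These cylinders have height greater than $a/b_0\ge1$, so the closed geodesics of $C$ cannot cross them. Hence $E\supset C$, and $E$ has area at least $a_0$. The description of $E$ is the same on every $h_\tau Z$.

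\textbf{Step 2: good times.} Only finitely many saddle connections and cores on $Z$ have length less than $1$. So, for large $\Lambda$, each non-horizontal one has length at least $1$ at some time in $[0,\Lambda]$. The horizontal saddle connections have length at least $\kappa$. By Theorem~\ref{quoted}(3),
\begin{equation}\label{good1}
\sys(h_\tau Z)\ge c_0\kappa
\end{equation}
outside a subset of $[0,\Lambda]$ of measure at most $\Lambda/4$.

Let $C'$ be a large non-horizontal cylinder whose core has height $y$. Let $I_{C'}(b)$ be the set of $\tau\in[0,\Lambda]$ at which its circumference is less than $b$. Then $|I_{C'}(b_0)|\le2b_0/y$. The circumference is $y$-Lipschitz in $\tau$ and reaches $b_1$ in $[0,\Lambda]$. So, if $I_{C'}(b_0)$ is non-empty, then $|I_{C'}(b_1)|\ge(b_1-b_0)/y$. In all cases,
\[
|I_{C'}(b_0)|\le\frac{4b_0}{b_1}|I_{C'}(b_1)|\le\frac1{4N}|I_{C'}(b_1)|.
\]
A large cylinder of circumference less than $b_1$ has height greater than $b_1$. Any two such cylinders are therefore disjoint, and $\sum_{C'}|I_{C'}(b_1)|\le N\Lambda$. Consequently, outside a further set of measure at most $\Lambda/4$,
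\begin{equation}\label{good2}
\text{every large cylinder on $h_\tau Z$ of circumference less than $b_0$ is horizontal.}
\end{equation}

\textbf{Step 3: a transverse saddle connection.} Suppose that $\tau$ satisfies \eqref{good1} and \eqref{good2}. Some Delaunay triangle of $h_\tau Z$ meets $E$ in area at least $a_0/N=4a$. Suppose that its disc had radius at least $R$. Lemma~\ref{delaunay} would then give a cylinder of circumference less than $b_0$ meeting $E$ in area at least $3a$. This contradicts \eqref{good2} and the definition of $E$.

So the triangle has sides of length at most $2R$ and area at least $4a$. One of its sides $w$ has height between $2a/R$ and $2R$. The holonomies of $s$ and $w$ on $h_\tau Z$ thus range over a compact set of bases that depends only on $\delta$. Hence $Q=P(s,w)$ lies within a distance $D=D(\delta)$ of $z_\tau$.

At $Q$, the saddle connections $s$ and $w$ are orthogonal and have length at most $\sqrt{2R\kappa}<\delta$. Also $\sys(Q)\ge c_0\kappa e^{-D}$. Taking $\rho=c_0\kappa e^{-D}/2$, we get $Q\in\mathcal S$. This holds for a set of $\tau\in[0,\Lambda]$ of measure at least $\Lambda/2$.
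\end{proof}

\section{Parabolic directions}\label{sec-par}

A direction is \emph{periodic} if the cylinders in that direction fill the surface. It is \emph{parabolic} if, in addition, their moduli are commensurable. In that case a multi-twist in the cylinders is an affine automorphism with non-trivial unipotent derivative fixing the direction. We apply the same words to saddle connections and cylinders lying in such a direction. A \emph{Thurston--Veech surface} is a surface with at least two parabolic directions.

\subsection{Non-parabolic directions}
We first record a computation used by Vorobets \cite{Vor96} and Smillie--Weiss \cite{SW10}. Let $C_1,C_2$ be horizontal cylinders with circumferences $c_1,c_2$ and heights $y_1,y_2$. The cylinder $C_i$ is crossed by saddle connections with holonomies $(x_i+nc_i,y_i)$, $n\in\Z$. The determinants formed from one of these in $C_1$ and one in $C_2$ fill a coset of
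\begin{equation}\label{group}
\Z c_1y_2+\Z c_2y_1.
\end{equation}
The ratio of the two generators is the ratio of the moduli.

\begin{lem}\label{nonpar}
Let $(v,w)$ be a pair such that $v$ is not parabolic. Then there are pairs $(u_n,u_n')$ whose directions tend to that of $v$, with
\[
v\wedge u_n\le v\wedge w\qquad\text{and}\qquad u_n\wedge u_n'\to0.
\]
\end{lem}
\begin{proof}
Assume that $v$ is horizontal. If $v$ is not periodic, the horizontal flow has a minimal component. Let $J$ be a short vertical segment entering it from a singularity. Some separatrix is dense in the component, so it meets the interior of $J$. Flow $J$ horizontally, in the appropriate sense, until an interior point first hits a singularity. The segment joining the singular endpoint of $J$ to this singularity is a saddle connection with height in $(0,|J|)$. Letting $|J|\to0$ gives the $u_n'$, and we take $u_n=v$.

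If $v$ is periodic, let $C_1$ be a horizontal cylinder crossed by $w$. Choose $C_2$ with modulus incommensurable to that of $C_1$. The group \eqref{group} is dense. So there are saddle connections $u_n$ crossing $C_1$ and $u_n'$ crossing $C_2$ with $0<u_n\wedge u_n'\to0$. Their heights are fixed, so both lengths tend to infinity and their directions tend to the horizontal. Finally, the height of $u_n$ is at most that of $w$.
\end{proof}

\subsection{Two parabolic directions}
The next lemma is due to Thurston \cite{Thu88} and Veech \cite{Vee89}. Total reality was observed by Hubert and Lanneau \cite{HL06}.

\begin{lem}\label{TV}
Let a marked surface $Y$ have two parabolic directions.
\begin{enumerate}
\item The plane $V(Y)$ is determined by the isotopy classes of the oriented core curves in these directions and the ratios of moduli within each direction.
\item After applying an element of $\mathrm{GL}_2^+(\R)$, all periods lie in $K^2$ for a totally real number field $K$.
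\end{enumerate}
In particular, the Thurston--Veech surfaces in $\HH$ form countably many $G$-orbits.
\end{lem}
\begin{proof}
Make the two directions horizontal and vertical. Let $y$ be the vector of heights of the horizontal cylinders, and $x$ the vector of widths of the vertical ones. Let $I$ be the matrix of intersection numbers of the core curves. Computing circumferences gives
\[
Ix=\lambda\diag(\alpha)y,\qquad I^Ty=\lambda'\diag(\beta)x.
\]
Here $\lambda,\lambda'>0$, and $\alpha,\beta$ are positive rational vectors determined by the ratios of moduli. Thus $y$ is a positive eigenvector of the rational matrix $\diag(\alpha)^{-1}I\diag(\beta)^{-1}I^T$.

This matrix is irreducible, since the union of the core curves is connected. It is also conjugate to a symmetric matrix. By the Perron--Frobenius theorem, $y$ and $x$ are determined up to scale. They can be scaled to have entries in the totally real field $K=\Q(\lambda\lambda')$. The classes $\mathbf y(Y)$ and $\mathbf x(Y)$ are the combinations, with coefficients $y$ and $x$, of the classes dual to the core curves. Both assertions follow.
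\end{proof}

\begin{prop}\label{gap}
Let $X$ be a Thurston--Veech surface. There is $\eta_X>0$ such that $c\wedge u\ge\eta_X$ whenever $c$ is the core of a cylinder in a parabolic direction and $u$ is a saddle connection not parallel to $c$.
\end{prop}
\begin{proof}
A linear map multiplies all cross products by one constant. So we may assume that the periods lie in $K^2$, as in Lemma~\ref{TV}. The determinants of pairs of periods generate a finitely generated subgroup $M\subset K$. Only finitely many elements of $M$ have all their conjugates bounded by a given constant. Let $A\in M$ be the total area, and let $\sigma$ range over the embeddings $K\to\R$.

Consider a parabolic direction with cylinders $C_1,\dots,C_m$, where $C_1$ has core $c$. The core of $C_i$ is $t_ic$ with $t_i\in K$ positive. Let $A_i\in M$ be the area of $C_i$. Its modulus is $A_i/(t_i^2|c|^2)$, so
\begin{equation}\label{areas}
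A_i=q_it_i^2A_1\qquad\text{with }q_i\in\Q_{>0}.
\end{equation}
For fixed $\sigma$, the numbers $\sigma(A_i)$ therefore all have the same sign. Their sum is $\sigma(A)$, so $|\sigma(A_i)|\le|\sigma(A)|$. It follows that the $A_i$ belong to a finite set that does not depend on the parabolic direction. Hence there is $B=B(X)$ with
\[
B^{-1}\le|\sigma(A_i)|/A_i\le B\qquad\text{for all }i,\sigma.
\]
Dividing the conjugate of \eqref{areas} by \eqref{areas} now gives $B^{-1}\le|\sigma(t_i)|/t_i\le B$.

Let $p_i=A_i/t_i$. This is the cross product of $c$ with a saddle connection crossing $C_i$ once, so $p_i\in M$. We have shown that $|\sigma(p_i)|\le B^2p_i$ for all $\sigma$. Therefore the $p_i$ that are at most $1$ lie in a finite set of positive numbers depending only on $X$. A saddle connection $u$ not parallel to $c$ crosses some $C_i$, and then $c\wedge u\ge p_i$.
\end{proof}

\section{Hausdorff dimension of divergent directions}\label{sec-main}

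Fix a non-lattice surface $X$ and $\ep\in(0,1/10)$. If $X$ is not a Thurston--Veech surface, put $\eta_X=1$.

\subsection{Levels}
Choose $\delta_k\downarrow0$ with $\delta_1<1/10$ and $3R_0\delta_1<\eta_X$. Put $r_k=\sqrt{3R_0\delta_k}$, so that $r_k\ge3\delta_k$. Let $\eta_k,\rho_k$ be given by Proposition~\ref{count} for $\delta_k$, and write $\Psi_k=\Psi_{\delta_k,\rho_k}$.

A real function on $\D$ has only countably many local minimum values, since each of them is its minimum over some member of a countable base. By Lemma~\ref{TV}, we can therefore choose $\lambda_k\in(1,2)$ that is not a local minimum value of $\Psi_k$ on the disc of any Thurston--Veech surface. Define
\[
\OO_k=\{\Psi_k<\lambda_k\},\qquad\KK_k=\{\Psi_k\le\lambda_k\}.
\]
The first set is open and the second is compact. Each $Y\in\KK_k$ has $\sys(Y)\ge\rho_k/2$, and carries a pair $(v,w)$ with
\begin{equation}\label{base}
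|v|,|w|<2\delta_k,\qquad\sin\angle(v,w)>1/4.
\end{equation}

\subsection{Traps}

\begin{defn}
A surface $Y\in\KK_k$ is \emph{free} if it has saddle connections $u_0,u_1,u_2,u_3$, not necessarily distinct, with
\[
|u_0|<3\delta_k,\qquad u_0\wedge u_1<r_k^2,\qquad u_1\wedge u_2<r_k^2,\qquad0<u_2\wedge u_3<\eta_{k+1}.
\]
Otherwise $Y$ is a \emph{trap}. We denote the set of traps in $\KK_k$ by $\FF_k$.
\end{defn}

Freeness is an open condition, so $\FF_k$ is compact.

\begin{lem}\label{traps}
There are a compact set $B\subset G$ and finitely many surfaces $Y_1,\dots,Y_m$, none of them in $GX$, such that $\FF_k\subset\bigcup_iBY_i$.
\end{lem}
\begin{proof}
Let $Y\in\FF_k$, with $(v,w)$ as in \eqref{base}. If $v$ were not parabolic, Lemma~\ref{nonpar} would show that $Y$ is free, through $(v,v,u_n,u_n')$. So $v$ is parabolic, and likewise $w$. Thus $Y$ is a Thurston--Veech surface.

Take a cylinder on $Y$ with core $c$ of length at most $R_0$. After exchanging $v$ and $w$ if necessary,
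\[
0<c\wedge v\le2R_0\delta_k<\min\{r_k^2,\eta_X\}.
\]
Let $u$ be a saddle connection on the boundary of this cylinder. If $u$ were not parabolic, Lemma~\ref{nonpar} applied to $(u,v)$ would show that $Y$ is free, through $(v,u,u_n,u_n')$. So $c$ is parabolic. If $X$ is a Thurston--Veech surface, Proposition~\ref{gap} now gives $Y\notin GX$. If $X$ is not one, this is clear.

Next let $Z_n\to Y$ be traps, with compatible markings. We claim that $V(Z_n)=V(Y)$ for large $n$.

A saddle connection $u$ parallel to $v$ on $Y$ persists on $Z_n$, where $v\wedge u\to0$. Since $(v,v,v,u)$ does not make $Z_n$ free, $u$ is parallel to $v$ on $Z_n$ for large $n$. Hence the cylinder decomposition in the direction of $v$ persists.

Let $C_1$ be a cylinder of this decomposition crossed by $w$, and let $C_2$ be any other. The ratio of their moduli on $Z_n$ tends to the ratio on $Y$. Suppose that the two ratios differ along a subsequence. Then the ratio on $Z_n$ is irrational or has denominator tending to infinity. So the group \eqref{group} of $Z_n$ has positive elements tending to zero. Each of its cosets then also has positive elements tending to zero. We get saddle connections $u$ crossing $C_1$ and $u'$ crossing $C_2$ with
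\[
0<u\wedge u'<\eta_{k+1},\qquad v\wedge u\le v\wedge w<r_k^2.
\]
This makes $Z_n$ free, a contradiction.

So the ratios of moduli agree for large $n$. The same holds in the direction of $w$, and Lemma~\ref{TV}(1) proves the claim. By \eqref{sameV}, the traps near $Y$ have the form $AY$ with $A$ near the identity. Compactness of $\FF_k$ completes the proof.
\end{proof}

\begin{lem}\label{shadow}
Let $B\subset G$ be compact and let $Y_1,\dots,Y_m\in\HH\setminus GX$. Only countably many directions $\theta$ admit times $t_n\uparrow\infty$, with bounded gaps, such that the sequence $g_{t_n}k_\theta X$ is precompact and has all its accumulation points in $\bigcup_iBY_i$.
\end{lem}
\begin{proof}
Fix a marking of $X$, and a metric on $\widetilde\HH$ invariant under the mapping class group. For a compact set $B'\subset G$, let $W(B')$ be the preimage of $\bigcup_iB'Y_i$ in $\widetilde\HH$. It is a locally finite union of compact pieces of orbits, so $V$ is locally constant on it. Since its image in $\HH$ is compact, $V$ takes the same value at any two sufficiently close points of $W(B')$.

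Let $\theta$ be as in the statement, and put $X_n=g_{t_n}k_\theta X\in\widetilde\HH$. There are $Z_n\in W(B)$ whose distance to $X_n$ tends to zero. The points $g_{t_{n+1}-t_n}Z_n$ and $Z_{n+1}$ lie in $W(B')$ for a fixed $B'$, and the distance between them tends to zero. So $V(Z_n)$ is eventually equal to a fixed plane $V$. This plane is the value of $V(\cdot)$ on a marking of some $Y_i$, so it belongs to a countable set independent of $\theta$. Moreover $V\ne V(X)$, since otherwise \eqref{sameV} would put $Z_n$ in $GX$.

Let $\zeta_\theta=\mathbf x(k_\theta X)$, so that $\mathbf x(X_n)=e^{t_n}\zeta_\theta$. By \eqref{monotone},
\[
\big\|\zeta_\theta-e^{-t_n}\mathbf x(Z_n)\big\|_{k_\theta X}\le\big\|\mathbf x(X_n)-\mathbf x(Z_n)\big\|_{X_n}.
\]
The right side tends to zero, because the $X_n$ project to a precompact set. Hence $\zeta_\theta\in V\cap V(X)$. This intersection is at most a line, and it determines $\theta$ modulo $\pi$.
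\end{proof}

\subsection{Loops and bridges}
Let $Y\in\KK_k$ and $j\in\{k,k+1\}$. Define $\ell_{k,j}(Y)\in(0,\infty]$ to be the infimum of the numbers $T$ for which there are two patterns $A,A'$ at $o$, with lengths in $[L_0,T]$, such that:
\begin{enumerate}
\item[(i)] every $Q\in A\cup A'$ lies in $\OO_j$;
\item[(ii)] $\sys<C_1r_k$ on $[o,Q]$ for every $Q\in A\cup A'$;
\item[(iii)] each point of $A$ and each point of $A'$ subtend an angle at least $1/4$ at $o$.
\end{enumerate}
These patterns are \emph{loops} if $j=k$ and \emph{bridges} if $j=k+1$. The same subsets $A,A'$ of $\D$ work for all surfaces near $Y$. Hence $\ell_{k,j}$ is upper semicontinuous. It is also rotation-invariant.

\begin{prop}\label{loops}
The function $\ell_{k,k}$ is finite on $\KK_k$, and $\ell_{k,k+1}$ is finite on $\KK_k\setminus\FF_k$.
\end{prop}
\begin{proof}
Let $(v,w)$ be as in \eqref{base}, and assume that $Y$ is free if $j=k+1$. The angle at $o$ between $\xi_v$ and $\xi_w$ exceeds $1/2$. By symmetry, it suffices to find a pattern satisfying (i) and (ii) whose points lie within angle $1/8$ of $\xi_v$. By Lemmas~\ref{chain} and~\ref{follow}, it is enough to find a set of points in $\OO_j$ with two properties: it follows a direction within angle $1/16$ of $\xi_v$, and each of its points is joined to $o$ by an $r_k$-chain with at most six terms.

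\textbf{Case 1: $v$ is not parabolic.} Lemma~\ref{nonpar} gives a pair $(u,u')$ with directions as close to $\xi_v$ as we like, with $v\wedge u<r_k^2$ and $u\wedge u'<\eta_j$. Apply Proposition~\ref{count} with $\delta=\delta_j$. The resulting set $\mathcal S$ lies in $\OO_j$ and follows $\xi_s$. As $s$ is shortest in its direction, $u'\wedge s\le u\wedge u'$. So $(v,u,u',s)$ is an $r_k$-chain from $o$ to each point of $\mathcal S$.

\textbf{Case 2: $v$ is parabolic.} We first find one point $Q$ in $\OO_j$ that is joined to $o$ by an $r_k$-chain with at most five terms, the first of length less than $3\delta_k$ at $o$.
\begin{itemize}
\item If $j=k+1$, apply Proposition~\ref{count} to the pair $(u_2,u_3)$ in the definition of freeness, and use the chain $(u_0,u_1,u_2,u_3,s)$.
\item If $j=k$ and $w$ is not parabolic, apply Case 1 to $w$.
\item If $j=k$ and $w$ is parabolic, then $Y$ is a Thurston--Veech surface. By the choice of $\lambda_k$, there are points $Q$ in $\OO_k$ arbitrarily close to $o$. Use the chain $(v)$.
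\end{itemize}
Let $\phi$ be a multi-twist in the direction of $v$. It acts on $\D$ as a parabolic isometry fixing $\xi_v$. It preserves $\OO_j$, cross products and the function $P\mapsto|v|_P$, and it permutes the horoballs $H(u,r_k)$. The points $\phi^nQ$, $n\in\Z$, are equally spaced along a horocycle centred at $\xi_v$, so they form a set that follows $\xi_v$. The first term of our chain has cross product less than $6\delta_k^2<r_k^2$ with $v$. Therefore $v$, followed by the image of the chain under $\phi^n$, is an $r_k$-chain from $o$ to $\phi^nQ$.
\end{proof}

By compactness there are constants $T_k$ with $\ell_{k,k}<T_k$ on $\KK_k$.

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{slow}]
The upper bound is Theorem~\ref{quoted}(4). For the lower bound, we may replace $\varphi$ by a smaller function that still tends to infinity. So assume that $\log\varphi$ is non-decreasing and $1$-Lipschitz, and put
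\[
\beta(t)=\min\{\ep t,\tfrac14\log\varphi(t)\}.
\]
We construct a tree in the disc of $X$. Each vertex has a level $k$ and lies in $\OO_k$. By Theorem~\ref{quoted}(1) and Proposition~\ref{count}, the disc contains a point $P_0$ in $\OO_1$. This is the root, and its level is $1$.

Let $P=\SO g$ be a vertex of level $k$, and put $t=d(P_0,P)$. Right multiplication by $g$ carries patterns at $o$ for the surface $gX$ to patterns at $P$ for $X$. We choose the children of $P$ by the following rule.

\smallskip
\noindent\textbf{Crossing a bridge.} If
\begin{equation}\label{rule}
\max\{\ell_{k,k+1}(P),\ T_{k+1},\ \log(1/\rho_{k+1})\}<\beta(t),
\end{equation}
the children form a bridge of length less than $\beta(t)$, and they have level $k+1$.

\smallskip
\noindent\textbf{Looping.} Otherwise the children form a loop of length less than $T_k$, and they have level $k$.

\smallskip
In either case two patterns $A,A'$ are available. By (iii), one of them makes an angle at least $1/8$ with the direction of the parent of $P$, and we use that one. So (T1) and (T2) hold.

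Since $d(P_0,\cdot)$ increases along branches and $\beta$ is non-decreasing, the rule gives
\begin{equation}\label{budget}
L(P)\le\max\{T_1,\beta(t)\},\qquad\log(1/\rho_k)\le\max\{\log(1/\rho_1),\beta(t)\}
\end{equation}
at every vertex. In particular (T3) holds. Now consider a branch $P_0,P_1,\dots$ with limit $\theta$. By Lemma~\ref{tree}, the ray from $o$ to $\theta$ stays within bounded Hausdorff distance of the broken geodesic through the branch.

\smallskip
\noindent\textbf{Branches of bounded level.} Suppose that the level is eventually equal to $k$. Then \eqref{rule} fails for all large $n$, although $\beta\to\infty$. Hence $\ell_{k,k+1}(P_n)\to\infty$. By Proposition~\ref{loops} and upper semicontinuity, the surfaces at $P_n$ can accumulate in $\KK_k$ only on $\FF_k$. The steps $d(P_n,P_{n+1})$ are bounded, and each $P_n$ is within bounded distance of the ray.

By Lemma~\ref{traps}, the direction $\theta$ therefore satisfies the hypothesis of Lemma~\ref{shadow}. Here the surfaces $Y_i$ depend only on $k$, and the compact set can be taken from a fixed countable exhaustion of $G$. So these branches have only countably many limits.

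\smallskip
\noindent\textbf{Branches of unbounded level.} Here (ii) shows that $\sys\to0$ along the broken geodesic, and hence along the ray. Thus $\theta\in\Div(X)$.

Let $P_n$ have level $k$, and put $t_n=d(P_0,P_n)$. For large $n$, \eqref{budget} shows that on $[P_n,P_{n+1}]$
\[
\sys\ge\tfrac12\rho_ke^{-L(P_n)}\ge\tfrac12e^{-2\beta(t_n)}\ge\tfrac12\varphi(t_n)^{-1/2}.
\]
Points of this segment are at distance at least $t_n-O(1)$ from $o$. Since $\log\varphi$ is non-decreasing and Lipschitz, there is $c>0$ such that $\sys(g_tk_\theta X)\ge c\,\varphi(t)^{-1/2}$ for all large $t$. This is eventually larger than $1/\varphi(t)$.

\smallskip
So the set in the theorem contains all but countably many limits of branches. By Lemma~\ref{tree}, its dimension is at least $(1-6\ep)/(2+2\ep)$. Let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $X$ is not a lattice surface, apply Theorem~\ref{slow} and Theorem~\ref{quoted}(4). Otherwise let $\Gamma$ be its Veech group. A ray that diverges in $\HH$ also diverges in $G/\Gamma$, so it ends at a parabolic fixed point of $\Gamma$. Such a direction is periodic \cite{Vee89}, and hence contains a saddle connection.
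\end{proof}

\section{Further consequences}\label{sec-further}

\subsection{Quadratic differentials}
Let $q$ be a half-translation surface of finite area with non-empty singular set. Mark the full preimage of this set on the orientation double cover. Up to sign and a common scale, the two surfaces have the same holonomies of saddle connections. So they have the same divergent directions. By the cross product criterion of \cite{SW10}, one is a lattice surface exactly when the other is. Theorems~\ref{main} and~\ref{slow} therefore hold for $q$.

\subsection{Billiards}
Theorem~\ref{main} applies to the unfolding of any polygon whose angles are rational multiples of $\pi$. Unfoldings form a null set in each stratum of genus at least two, so results on almost every surface do not reach them. We conclude that a rational polygon either has the lattice property or has a set of divergent directions of dimension $1/2$.

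\begin{rem}
Divergence here is taken in the stratum, as in \cite{CHM11}. We do not prove that the underlying unmarked Riemann surfaces diverge in $\mathcal M_g$. Nor do we answer the question of Chaika and Masur \cite{CM20} whether the non-uniquely ergodic directions of a surface can have a dimension other than $0$ or $1/2$.
\end{rem}

\begin{thebibliography}{AAEKMU}

\bibitem[AAEKMU]{AAEKMU} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil, S. Mirzadeh and C. Uyanik, \emph{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc. 23 (2021); arXiv:1711.10542.

\bibitem[AM]{AM} P. Apisa and H. Masur, \emph{Divergent on average directions of Teichm\"uller geodesic flow}, J. Eur. Math. Soc. 24 (2022); arXiv:1803.00093.

\bibitem[AC15]{AC15} J. Athreya and J. Chaika, \emph{The Hausdorff dimension of non-uniquely ergodic directions in $\HH(2)$ is almost everywhere $1/2$}, Geom. Topol. 19 (2015).

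\bibitem[AGY06]{AGY06} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[BJ97]{BJ97} C. Bishop and P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CM20]{CM20} J. Chaika and H. Masur, \emph{The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$}, Invent. Math. 222 (2020).

\bibitem[Che03]{Che03} Y. Cheung, \emph{Hausdorff dimension of the set of nonergodic directions}, Ann. of Math. 158 (2003).

\bibitem[Che04]{Che04} Y. Cheung, \emph{Slowly divergent geodesics in moduli space}, Conform. Geom. Dyn. 8 (2004).

\bibitem[CHM11]{CHM11} Y. Cheung, P. Hubert and H. Masur, \emph{Dichotomy for the Hausdorff dimension of the set of nonergodic directions}, Invent. Math. 183 (2011).

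\bibitem[CM06]{CM06} Y. Cheung and H. Masur, \emph{Minimal non-ergodic directions on genus-2 translation surfaces}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem[FM01]{FM01} J. L. Fern\'andez and M. V. Meli\'an, \emph{Escaping geodesics of Riemannian surfaces}, Acta Math. 187 (2001).

\bibitem[HL06]{HL06} P. Hubert and E. Lanneau, \emph{Veech groups without parabolic elements}, Duke Math. J. 133 (2006).

\bibitem[HS04]{HS04} P. Hubert and T. Schmidt, \emph{Infinitely generated Veech groups}, Duke Math. J. 123 (2004).

\bibitem[Mas92]{Mas92} H. Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. 66 (1992).

\bibitem[MS91]{MS91} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

\bibitem[MT02]{MT02} H. Masur and S. Tabachnikov, \emph{Rational billiards and flat structures}, Handbook of dynamical systems, Vol. 1A, North-Holland, 2002.

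\bibitem[McM03]{McM03} C. McMullen, \emph{Teichm\"uller geodesics of infinite complexity}, Acta Math. 191 (2003).

\bibitem[MW02]{MW02} Y. Minsky and B. Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).

\bibitem[MY25]{MY25} M. Mj and W. Yang, \emph{Hausdorff dimension of non-conical and Myrberg limit sets}, arXiv:2506.04955.

\bibitem[SW08]{SW08} J. Smillie and B. Weiss, \emph{Veech's dichotomy and the lattice property}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem[SW10]{SW10} J. Smillie and B. Weiss, \emph{Characterizations of lattice surfaces}, Invent. Math. 180 (2010).

\bibitem[Thu88]{Thu88} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

\bibitem[Vee89]{Vee89} W. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).

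\bibitem[Vor96]{Vor96} Ya. Vorobets, \emph{Planar structures and billiards in rational polygons: the Veech alternative}, Russian Math. Surveys 51 (1996).

\bibitem[Vor05]{Vor05} Ya. Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Contemp. Math. 385 (2005).

\bibitem[Wei26a]{Wei26a} Y. Wei, \emph{Hausdorff dimension of nonergodic directions in higher genus via effective equidistribution}, arXiv:2611.07833.

\bibitem[Wei26b]{Wei26b} Y. Wei, \emph{Nonergodic directions and arbitrarily slow divergence for typical surfaces in $\HH_1(1,1)$}, arXiv:2612.03787.

\bibitem[WY26]{WY26} Y. Wei and P. Yang, \emph{Hausdorff dimension of non-uniquely ergodic directions in eigenform loci}, arXiv:2607.24181.

\end{thebibliography}

\end{document}
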